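\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{problem}{Problem}
\newtheorem*{claim}{Claim}

\begin{document}

\title{Enumeration of topological graphs\\ with two crossings per pair of edges}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A drawing of a graph is {\em $2$-simple\/} if independent edges cross at most twice and adjacent edges cross at most once. Two drawings are {\em weakly isomorphic\/} if the same pairs of edges cross in both.

We prove that a graph with $m$ edges and maximum degree at most $(1-\varepsilon)m$ has $2^{m^{4/3+o(1)}}$ weak isomorphism classes of $2$-simple drawings. Up to the $o(1)$ term, this answers a question of Kyn\v cl. For $K_n$ the number is $2^{n^{8/3+o(1)}}$, which improves both the lower bound $2^{\Omega(n^2\log n)}$ and the upper bound $2^{o(n^4)}$ of Pach and T\'oth. The upper bound comes from a structural theorem: if every two of $n$ curves in the plane cross at most twice, then their intersection graph is a union of complete bipartite graphs with $n^{4/3+o(1)}$ vertices in total. The exponent $4/3$ is optimal.
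\end{abstract}

\section{Introduction}

By a {\em curve\/} we mean a simple arc in the plane. A finite family of curves is {\em $2$-intersecting\/} if any two members share at most two points, each shared point is a proper crossing, and no point lies on three curves. Its {\em intersection graph\/} has the curves as vertices and the crossing pairs as edges.

A {\em topological graph\/} is a drawing of a graph with distinct points as vertices and curves as edges. Edges may meet only in common endpoints and proper crossings, they avoid all other vertices, and each crossing belongs to just two of them. The drawing is {\em simple\/} if any two edges share at most one point, and {\em $2$-simple\/} if they share at most two. Two drawings of a labeled graph $G$ are {\em weakly isomorphic\/} if the same pairs of edges cross in both. Let $T_2(G)$ be the number of weak isomorphism classes of $2$-simple drawings of $G$. Pach and T\'oth obtained the following estimates.

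\begin{theorem}{\rm\cite{PT}}
We have $2^{\Omega(n^2\log n)}\le T_2(K_n)\le 2^{o(n^4)}$.
\end{theorem}

Kyn\v cl~\cite{K} proved much stronger upper bounds for simple drawings of arbitrary graphs. He noted that his methods break down when a second crossing is allowed, and asked for the value of $T_2(G)$. For a matching with $m$ edges he derived the lower bound $2^{\Omega(m^{4/3})}$ from constructions of touching curves, which go back to Pach and Sharir~\cite{PS}. We determine the exponent for every graph that is not close to a star.

\begin{theorem}\label{t_main}
Let $\varepsilon>0$ and let $G$ be a graph with $m$ edges. Then
$$T_2(G)\le 2^{O(m^{4/3+\varepsilon})}.$$
If $\Delta(G)\le(1-\varepsilon)m$ and $m$ is sufficiently large, then
$$T_2(G)\ge 2^{\Omega(m^{4/3})}.$$
In particular, $T_2(K_n)=2^{n^{8/3+o(1)}}$.
\end{theorem}

Intersection graphs of $2$-intersecting families are also called {\em string graphs of rank $2$}. Pach and T\'oth~\cite{PT} showed that there are $2^{o(n^2)}$ of them on $n$ vertices. Theorem~\ref{t_main} for matchings reads as follows.

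\begin{theorem}\label{t_strings}
There are $2^{n^{4/3+o(1)}}$ string graphs of rank $2$ with $n$ vertices.
\end{theorem}

For comparison, for curves crossing at most once Kyn\v cl~\cite{K} proved the upper bound $2^{O(n^{3/2}\log n)}$. Fox, Pach and Suk~\cite{FPS} reduced it to $2^{O(n^{4/3}\log^2n)}$ when the curves are also $x$-monotone, and gave the lower bound $2^{\Omega(n^{4/3})}$. So neither dropping monotonicity nor allowing a second crossing changes their exponent.

A {\em biclique cover\/} of a graph is a collection of complete bipartite subgraphs ({\em bicliques\/}) that together contain every edge. Its {\em size\/} is the sum of their numbers of vertices. Our main result is the following.

\begin{theorem}\label{t_cover}
For every $\varepsilon>0$, the intersection graph of a $2$-intersecting family of $n$ curves has a biclique cover of size $O(n^{4/3+\varepsilon})$.
\end{theorem}

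A cover of size $w$ can be written down with $O(w\log n)$ bits. The edges of a $2$-simple drawing, slightly shortened, form a $2$-intersecting family. Hence Theorem~\ref{t_cover} implies the upper bounds above, and the lower bounds show that its exponent is optimal. The theorem also applies to closed curves, which can be cut open. Even for circles, the general bound for semialgebraic graphs~\cite{Do} gives only $O(n^{3/2+\varepsilon})$.

The difficulty lies in the pairs that cross twice, called {\em lenses}, since they cannot be recognized from the positions of the endpoints. Tamaki and Tokuyama~\cite{TT} proved that $n$ pseudo-parabolas form $O(n^{5/3})$ nonoverlapping lenses. This was improved to $O(n^{3/2}\log n)$ by Marcus and Tardos~\cite{MT} and to $O(n^{3/2})$ by Janzer, Janzer, Methuku and Tardos~\cite{JJMT}; see~\cite{A+,CP} for work on true circles and parabolas. We need the exponent $4/3$ here, and we prove it along the way. By itself, such a bound only cuts the curves into $n^{4/3+o(1)}$ pieces that cross at most once, and these are too many to be treated as independent curves. We therefore use it at every scale of a recursive decomposition.

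Section~\ref{s_para} deals with pseudo-parabolas. In Section~\ref{s_general} we pass to arbitrary curves and finish the proof of Theorem~\ref{t_cover}. The lower bound is proved in Section~\ref{s_lower}.

\section{Preliminaries}

Throughout, $N$ is a large upper bound on the number of curves. We write $X\lesssim Y$ if $X\le N^{o(1)}Y$, uniformly in the curves, and $X\approx Y$ if $X\lesssim Y\lesssim X$. If a construction loses a factor $N^{O(\varepsilon)}$ for every fixed $\varepsilon>0$, we let $\varepsilon$ tend to $0$ slowly enough for the loss to be $N^{o(1)}$. Families denoted by $A$ and $B$ have $a$ and $b$ members, unless stated otherwise.

The {\em sides\/} of a lens are the two arcs between its crossings. Two lenses {\em overlap\/} if they have intersecting sides on a common curve. A {\em packing\/} is a set of pairwise nonoverlapping lenses. For a family $C$, let $\nu(C)$ be the maximum size of a packing and $\kappa(C)$ the minimum size of a biclique cover of the intersection graph. For disjoint $A,B\subseteq C$, the numbers $\nu(A,B)$ and $\kappa(A,B)$ are defined using only the pairs in $A\times B$. The letter $\mu$ stands for either $\nu$ or $\kappa$.

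The following tools are standard.

\begin{lemma}\label{l_compare}
Let $u_1,\dots,u_d$ be real functions on $A$ and $v_1,\dots,v_d$ real functions on $B$. The pairs $(f,g)$ with $u_i(f)<v_i(g)$ for all $i$ can be partitioned into bicliques so that every element lies in $O(\log^d(a+b))$ of them.
\end{lemma}

\begin{proof}
For $d=1$, split all the values at the median, take the biclique between the two halves, and recurse in each half. Then use induction on $d$.
\end{proof}

\begin{lemma}\label{l_overlap}
Let $\mathcal L$ be a multiset of lenses such that on each curve, every point lies in at most $W$ sides. Then $\mathcal L$ contains a packing of size at least $|\mathcal L|/(8W+1)$.
\end{lemma}

\begin{proof}
Of two intersecting sides on a curve, one contains an endpoint of the other. So at most $4W|\mathcal L|$ pairs overlap, and Tur\'an's theorem applies.
\end{proof}

\begin{lemma}\label{l_uniform}
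Let $k$ maps be defined on a set $E$ with $|E|\le N^2$, where $k$ is fixed. There is $E'\subseteq E$ with $|E'|\approx|E|$ such that for each map, all its nonempty fibers in $E'$ have the same size up to a factor $N^{o(1)}$.
\end{lemma}

\begin{proof}
Put $D=(3\log_2 N)^k$. There are numbers $m_1,\dots,m_k$ such that at least $|E|/D$ elements lie, for every $i$, in a fiber of the $i$th map of size in $[m_i,2m_i)$. From these elements, repeatedly delete any fiber of an $i$th map whose current size is below $m_i/(2kD)$. At most $|E|/(2D)$ elements get deleted.
\end{proof}

A {\em wiring diagram\/} is a sequence of linear orders of a set of {\em wires}, each obtained from the previous one by a {\em swap\/} of two neighbors.

\begin{observation}\label{o_visit}
Suppose that during some period at most $w^2$ swaps occur within distance $w$ of a band of $w$ consecutive positions. Then only $O(w)$ wires visit the band in this period.
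\end{observation}

Indeed, a visitor that starts at distance more than $w$ takes part in at least $w$ of these swaps.

The {\em alternation\/} of two real functions on an ordered set is the number of sign changes of their difference, with zeros ignored. Sets are identified with their characteristic functions. Sorting stably at each element in turn gives the following form of point--curve duality; compare~\cite{AS,G}.

\begin{observation}\label{o_sort}
Finitely many functions on a finite ordered set $A$ are the wires of a diagram in which, for each $f\in A$ in turn, there is a moment when the wires are sorted by their values at $f$. The number of swaps of two wires exceeds their alternation by at most one.
\end{observation}

\section{Pseudo-parabolas}\label{s_para}

{\em Pseudo-parabolas\/} are graphs of continuous functions on a common interval that form a $2$-intersecting family. They are {\em pseudolines\/} if any two cross at most once. We may assume that the crossings have distinct $x$-coordinates, and that the endpoints of all intervals chosen below avoid them. In this section we prove the following.

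\begin{theorem}\label{t_para}
Every family $C$ of pseudo-parabolas satisfies $\nu(C)\lesssim|C|^{4/3}$. For disjoint $A,B\subseteq C$ and $\mu\in\{\nu,\kappa\}$ we have
\begin{equation}\label{e_main}
\mu(A,B)\lesssim(ab)^{2/3}+a+b+\nu(A)+\nu(B).
\end{equation}
\end{theorem}

\subsection{Blocks}

A {\em block\/} $Z=(I,A,B)$ consists of an interval $I$ and two families of pseudo-parabolas, with $2$-intersecting union, such that all curves of $A$ are below all curves of $B$ at both ends of $I$. We call the curves of $A$ {\em lower\/} and those of $B$ {\em upper}, consider them only over $I$, and put $|Z|=ab$. A reflection exchanges the roles of $A$ and $B$. The {\em lenses of $Z$\/} are the crossing pairs $(f,g)\in A\times B$. The {\em span\/} of such a lens is the interval on which $f>g$. A {\em subblock\/} is a block $(I',A',B')$ with $I'\subseteq I$, $A'\subseteq A$ and $B'\subseteq B$.

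We write $\mu(Z)=\mu(A,B)$. A set of lenses of $Z$ has {\em cost\/} at most $w$ if it contains no packing larger than $w$ and is covered by bicliques of lenses of $Z$ of total size at most $w$.

A block is {\em rich\/} if it has at least $a^2b/\log N$ pairwise crossing triples with two lower curves and one upper curve, and at least $ab^2/\log N$ with one lower and two upper curves. A rich block has $\gtrsim ab$ lenses, $\gtrsim a^2$ crossings within $A$, and $\gtrsim b^2$ crossings within $B$. Blocks with $|Z|=0$ are always discarded.

\begin{lemma}\label{l_rich}
Every block $Z$ has a collection of rich subblocks over the same interval such that each curve lies in $\lesssim1$ of them, and the lenses lying in none of them have cost $\lesssim a+b$.
\end{lemma}

\begin{proof}
Fix $\varepsilon>0$. Choose a small $\phi>0$, put $t=\lceil3/\phi^2\rceil$, and choose a much smaller $\theta>0$. For a block $Z$ that is not rich, we find subblocks $Z_j$ that contain all lenses except for a set of cost $O_\varepsilon((a+b)\log(2ab))$, and such that every curve $h$ satisfies
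\begin{equation}\label{e_step}
\sum_{j:\,h\in Z_j}(|Z_j|/|Z|)^{\varepsilon}\le 1/2.
\end{equation}
By induction on $|Z|$, repeating this step puts each curve into at most $|Z|^\varepsilon$ rich blocks, at total cost $O_\varepsilon(|Z|^\varepsilon(a+b))$. This proves the lemma.

If $\min(a,b)<1/\theta$, no subblocks are needed. Otherwise assume, by symmetry, that the first condition of richness fails. Choose $g_1,\dots,g_t\in B$ independently at random. Let $A_i$ be the set of lower curves crossing $g_i$, and let $A_0$ consist of the remaining lower curves. Since $p(1-p)^t\le1/t$ for $p\in[0,1]$, the expected number of lenses in $A_0\times B$ is at most $ab/t$. The expected number of crossing pairs inside $A_1,\dots,A_t$ is at most $ta^2/\log N$. For large $N$ we may thus assume that these numbers are at most $\phi^2ab$ and $\theta^2a^2$.

{\bf The sets $A_i$ with $i\ge1$.} At most $2\theta a$ curves of $A_i$ cross more than $\theta a$ others. They form one subblock with $B$. Rank the other curves of $A_i$ from the bottom at the left end of $I$. No rank changes by more than $\theta a$ over $I$, so curves whose ranks differ by more than $2\theta a$ are disjoint.

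For $g\in B$ let $\rho(g)$ be the smallest rank of a curve crossing $g$, if there is one. Every curve of rank above $\rho(g)+2\theta a$ forms a lens with $g$, and the spans of these lenses have a common point. By Lemma~\ref{l_compare}, these lenses have the allowed cost. The other lenses lie in the subblocks formed, for $j=0,1,\dots$, by the curves with rank in $[j\theta a,(j+3)\theta a]$ and the curves $g$ with $\rho(g)\in[j\theta a,(j+1)\theta a)$. All the sets $A_i$ together contribute at most $5t(4\theta)^\varepsilon\le1/4$ to~\eqref{e_step}.

{\bf The set $A_0$.} Here we use a shallow cutting in the sense of Matou\v sek~\cite{M}. Count only the lenses in $A_0\times B$. At most $\phi a$ lower curves lie in more than $\phi b$ lenses, and at most $\phi b$ upper curves lie in more than $\phi a$ lenses. Each of these two sets forms a subblock with the whole opposite family, and is removed. Now if $f(x)>g(x)$, then at $x$ the curve $f$ is among the $k=\lceil\phi a\rceil$ highest lower curves, and $g$ is among the $\lceil\phi b\rceil$ lowest upper curves.

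Envelopes of pseudo-parabolas have linear complexity, so by Clarkson and Shor~\cite{CS} only $O(ak)$ crossings occur among the $2k$ highest positions. By Observation~\ref{o_visit}, we can divide $I$ into $O(1/\phi)$ intervals, in each of which only $O(\phi a)$ curves visit the $k$ highest positions. Do the same for the upper curves and overlay the two partitions. The lists of visitors give $O(1/\phi)$ subblocks over $I$, each with $O(\phi a)$ lower and $O(\phi b)$ upper curves, that contain all the remaining lenses.

Only $O(\phi^{\varepsilon/2}a)$ lower and $O(\phi^{\varepsilon/2}b)$ upper curves lie in more than $\phi^{-\varepsilon/2}$ lists. Again we remove these two sets and give each its own subblock. The contribution of $A_0$ to~\eqref{e_step} is
$O(\phi^\varepsilon+\phi^{\varepsilon^2/2}+\phi^{-\varepsilon/2}\phi^{2\varepsilon})$, which is at most $1/4$ for small $\phi$.
\end{proof}

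\subsection{Pseudolines on one side}

In this subsection $A$ is a family of pseudolines. Write $f\prec f'$ if $f$ is above $f'$ at the left end. Then
\begin{equation}\label{e_order}
f\prec f',\quad f(x)\ge f'(x),\quad f(x')\le f'(x')\qquad\text{imply}\qquad x\le x'.
\end{equation}
Two curves that form a lens of a given packing are called {\em partners}.

\begin{lemma}\label{l_base}
Let $B$ consist of arbitrary curves over the domain of $A$, and let $A\cup B$ be $2$-intersecting. Then $\kappa(A,B)\lesssim a+b\sqrt a$. If the curves of $B$ are $x$-monotone, then also $\nu(A,B)=O(a+b\sqrt a)$.
\end{lemma}

\begin{proof}
For $g\in B$, let $S(g)$ be the set of pseudolines passing above some point of $g$, and $S'(g)$ the set of those passing above all of $g$. The neighborhood of $g$ is $S(g)\setminus S'(g)$. We show that any two of these $2b$ sets have bounded alternation.

Let $f_1\prec f_2\prec\cdots$ lie alternately in $S(g)\setminus S(h)$ and $S(h)\setminus S(g)$. Below each $f_i$ choose a point of $g\cup h$ that is lowest on its vertical line. These points lie alternately on $g$ and $h$, and by~\eqref{e_order} they go from left to right. The crossings split $g\cup h$ into at most six arcs. By planarity, no two of the arcs contain four of the points alternately. So we get a Davenport--Schinzel sequence of order $2$ on six symbols, which has length at most $11$. The pair $S'(g),S'(h)$ is symmetric. Finally, suppose that $f_1\prec f_2\prec f_3$, where $f_1,f_3\in S'(h)\setminus S(g)$ and $f_2\in S(g)\setminus S'(h)$. Then $f_2$ is above both $f_1,f_3$ at a point of $g$, and below both at a point of $h$. This contradicts~\eqref{e_order}.

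By Observation~\ref{o_sort}, any $z$ of the sets split $A$ into $O(z^2)$ classes, since each swap creates one new initial segment of wires. Under this condition, the theorem of Chazelle and Welzl~\cite{CW} reorders $A$ so that each set consists of $O(\sqrt a\log 2a)$ intervals. Splitting the neighborhoods into dyadic intervals, and taking one biclique for each dyadic interval, gives the bound on $\kappa$.

For $\nu$, take a packing in which, say, the pseudoline always forms the upper side of the lens. Let $f_1\prec\dots\prec f_k$ be the common partners of $g,g'\in B$. Over both its lenses, $f_i$ is above all other $f_j$. By~\eqref{e_order}, both lenses of $f_i$ precede both lenses of $f_{i+1}$. For $1<i<k$ both $g$ and $g'$ are defined over the two lenses of $f_i$, and they cross between them. Hence $k\le4$, and the Cauchy--Schwarz inequality gives the bound.
\end{proof}

In a block, the last argument applies also to $i=1$ and $i=k$. Thus
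\begin{equation}\label{e_partners}
\text{two upper curves have at most as many common partners as crossings.}
\end{equation}

\begin{lemma}\label{l_partition}
Let $(I,A,B)$ be a block with $|A|\le a$, $|B|\le b$ and $a\le b^2$. Let $E_1,E_2$ be packings of its lenses, and let $1\le r\le b$. There is a partition of $A$ into $\lesssim r^2$ parts $A_j$ of size at most $\lceil a/r^2\rceil$, and there are sets $B_j\subseteq B$ of size $O(b/r)$, such that
\begin{enumerate}
\item[(i)] all but $\lesssim a+rb$ lenses of each $E_i$ lie in $\bigcup_j A_j\times B_j$;
\item[(ii)] for all but $\lesssim a+rb$ pairs $(f,g),(f',g)\in E_i$ consecutive along an upper curve $g$, the curves $f,f'$ lie in the same part;
\item[(iii)] if $E_1=E_2=\emptyset$, then each $g\notin B_j$ crosses all curves of $A_j$ or none.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that few upper curves pass through the lenses. This lets us turn the lenses into touchings, and then into incidences in a dual diagram.

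{\bf Curves entering the lenses.} Say that $g'\in B$ {\em enters\/} a lens $e=(f,g)$ if $g(x)<g'(x)<f(x)$ for some $x$. Let $E$ be one of the packings. We claim that after deleting $\lesssim a$ lenses from $E$, there are $\lesssim b^2$ pairs $(g',e)$ such that $g'$ enters $e\in E$. There are at most $2b^2$ pairs in which $g'$ crosses $g$ over the span of $e$. Let $U(e)$ be the set of the other curves entering $e$. Each of them stays above $g$ over the span of $e$, and forms a lens with $f$ inside that span.

Let $e=(f,g)$ and $e'=(f,h)$ be lenses of $E$, with $e$ to the left of $e'$. Consider two statements:
\begin{itemize}
\item[(L)] a partner $f_2$ of $h$, whose lens is to the right of $e'$, is above $g$ somewhere in the span of $e$;
\item[(R)] a partner $f_1$ of $g$, whose lens is to the left of $e$, is above $h$ somewhere in the span of $e'$.
\end{itemize}
They cannot both hold. Otherwise $f_1\prec f\prec f_2$, while $f_2>g>f_1$ at a point of the span of $e$ and $f_1>h>f_2$ at a later point, contrary to~\eqref{e_order}.

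Suppose that (L) fails, and let $g'\in U(e)$. Then $e'$ is the rightmost lens $(f_2,h)\in E$ such that $f_2$ forms a lens with $g'$ entirely to the left of it. Indeed, suppose that such a lens $(f_2,h)$ lies to the right of $e'$, and take $x$ in the span of $(f_2,g')$. If $x$ is to the right of $e'$, then $g'-h$ has the signs $-,+,-,+$ over $(f,g')$, over $e'$, at $x$, and over $(f_2,h)$, which is impossible. Otherwise $f(x)>f_2(x)>g'(x)$. Then $x$ is in the span of $e$, and (L) holds. Thus $g'$ and $h$ determine $e'$. The case when (R) fails is symmetric.

For a power of two $u$, consider the lenses with $u\le|U(e)|<2u$, and the pairs of them that are consecutive along a lower curve. By the previous paragraph there are at most $2b^2/u$ such pairs. Deleting one lens on each lower curve, for each $u$, proves the claim. We make these deletions in both packings.

{\bf The dual diagram.} For $g\in B$ and $i\in\{1,2\}$, let $\hat g$ be the pointwise maximum of $g$ and its partners in $E_i$. We get two such functions for each $g$. For $f\in A$, let $\sigma_{\hat g}(f)\in\{-1,0,1\}$ be the sign of $\max(f-\hat g)$. By general position, it is zero exactly for the partners. By~\eqref{e_order}, the order of the partners along $g$ agrees with $\prec$.

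The set where $f>\hat g$ is an intersection of intervals, and so an interval. Over an interval where $g<h$, we can have $\hat g>\hat h$ only where $f>\hat h$ for a partner $f$ of $g$, and then $h$ enters $(f,g)$. So for $g\ne h$ the alternation of $\hat g,\hat h$ is $O(1+d)$, where $d$ counts the lenses of either curve entered by the other. The alternation of the two functions of the same $g$ is at most twice its number of partners in $E_1$, and $|E_1|=O(b^2)$ by Lemma~\ref{l_base}. Hence the sum of all alternations is $\lesssim b^2$.

If $\sigma_{\hat g}(f)>\sigma_{\hat h}(f)$, then $f\le\hat h$ everywhere, and at some point $x_f$ we have $\hat g\le f$ and $\hat g<\hat h$. If $f\prec f'$ and the opposite inequality holds for $f'$, then~\eqref{e_order} gives $x_f<x_{f'}$. So the alternation of $\sigma_{\hat g},\sigma_{\hat h}$ is at most that of $\hat g,\hat h$. Observation~\ref{o_sort} now gives a diagram with $\lesssim b^2$ swaps. At the moment of $f$, the $d_f$ wires vanishing at $f$ are consecutive. By~\eqref{e_partners}, $\sum d_f^2=O(b^2)$.

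{\bf The partition.} Divide the positions into bands of width $w=\lceil b/r\rceil$, with a random shift. Call $f$ {\em bad\/} if its $d_f$ wires do not lie in one band. For a suitable shift, the sum of $d_f$ over bad $f$ and the number of swaps between different bands are both $\lesssim b^2/w\le rb$. Assign $f$ to a band containing one of its wires or, if $d_f=0$, a position next to the place where a zero would be sorted.

Cut each band in time after every $w^2$ swaps within distance $w$ of it, and after every $\lceil a/r^2\rceil$ assigned curves. This gives $\lesssim r^2$ rectangles. Let $A_j$ be the set of curves assigned to the $j$th rectangle, and $B_j$ the set of curves with a wire visiting it. By Observation~\ref{o_visit}, $|B_j|=O(w)$. Property (i) holds for all undeleted lenses whose lower curve is not bad. Property (iii) holds since a wire that misses a rectangle stays on one side of it. Finally, wires move between rectangles $\lesssim rb+r^2w\lesssim rb$ times in total, which gives (ii).
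\end{proof}

Call $\alpha\in[4/3,2]$ {\em admissible for $\mu$\/} if $\mu(Z)\lesssim(a+b)^\alpha$ for all blocks $Z$. By Lemma~\ref{l_compare}, the lenses of any family of pseudo-parabolas can be distributed into blocks so that each curve lies in $\lesssim1$ of them. So if $\alpha$ is admissible for $\nu$, then $\nu(C)\lesssim|C|^\alpha$ for every such family $C$.

Part (a) of the next lemma plays the role of Sz\'ekely's crossing argument~\cite{Sz}.

\begin{lemma}\label{l_lines}
Let $Z$ be a block whose lower curves are pseudolines.
\begin{enumerate}
\item[(a)] Let $\mathcal T$ be a set of triples $(f,f',g)$, each given with an interval containing the spans of two lenses $(f,g)$ and $(f',g)$. Suppose that the pairs $\{f,f'\}$ are distinct, and that triples sharing a curve have disjoint intervals. Then $|\mathcal T|\lesssim(ab)^{2/3}+a$.
\item[(b)] If the upper curves are pseudolines too, then $\nu(Z)\lesssim(ab)^{2/3}+a+b$.
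\item[(c)] If $a\ge b$ and $\alpha$ is admissible for $\mu$, then $\mu(Z)\lesssim(ab)^{\alpha/2}+a$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $a>b^2$ everything follows from Lemma~\ref{l_base}. For $b>a^2$, part (a) is trivial and (b) follows by symmetry. For the rest of (a) and (b), take $r=(a^2/b)^{1/3}$ in Lemma~\ref{l_partition}. Then $rb=(ab)^{2/3}$, and at most $(ab)^{2/3}$ pairs of lower curves lie in a common part.

(a) Number the triples $(f_i,f'_i,g)$ along each $g$. Let $E_1$ consist of the lenses $(f_i,g)$. Let $E_2$ consist of $(f_i,g)$ for odd $i$ and $(f'_i,g)$ for even $i$. By (ii), for all but $\lesssim a+rb$ triples with even $i$, the curves $f_i$, $f_{i-1}$ and $f'_i$ lie in one part. At least $(|\mathcal T|-b)/2$ triples have even $i$, and the bound follows.

(b) Let $E_1$ be a maximum packing. By~\eqref{e_partners}, the pairs $\{f,f'\}$ in (ii) are distinct.

(c) Put $r=N^\varepsilon$. Apply Lemma~\ref{l_partition} with a maximum packing if $\mu=\nu$, and with empty packings if $\mu=\kappa$. In both cases
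$$\mu(Z)\lesssim a+r^2b+\sum_j\mu(A_j,B_j).$$
Iterate this $i$ times, where $R=r^i$ is the largest power of $r$ not exceeding $a/b$. Each round costs $\lesssim a+r^2Rb\le2r^2a$. We are left with $\lesssim R^2$ blocks with $O(a/R^2)$ curves each. They contribute
$$\lesssim R^2(a/R^2)^\alpha\le r^2a^\alpha(b/a)^{2\alpha-2}\le r^2(ab)^{\alpha/2},$$
since $2\alpha-2\ge\alpha/2$.
\end{proof}

\subsection{Refining a block}

Suppose that the interval of a block is partitioned into subintervals, which we call {\em slabs}. A {\em system\/} is a collection of subblocks, each over one slab, such that every curve lies in $\lesssim1$ subblocks over each slab. Given $\alpha$, the {\em potential\/} of the system is the sum of $|Z|^{\alpha/2}$ over its blocks. Our aim is to pass to narrower slabs without increasing the potential.

\begin{lemma}\label{l_count}
Let $\alpha$ be admissible for $\nu$. Let a block with at most $a_0$ lower and $b_0$ upper curves be divided into slabs, and each slab into at most $K$ subslabs. Let $\mathcal P$ be a system over the slabs. Let $\mathcal C$ be a system of rich blocks over the subslabs, each a subblock of a specified parent in $\mathcal P$, and each with between $a$ and $2a$ lower and between $b$ and $2b$ upper curves. Then
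$$|\mathcal C|\lesssim K\min(a_0/a,\,b_0/b)^\alpha+\sum_{Z\in\mathcal P}\bigl(|Z|/(ab)\bigr)^{2/3}.$$
\end{lemma}

\begin{proof}
Suppose that a parent has $\xi a$ lower and $\eta b$ upper curves. Each child contains $\gtrsim a^2$ crossings of lower curves and $\gtrsim b^2$ crossings of upper curves, and each crossing is in $\lesssim1$ children. Hence
\begin{equation}\label{e_children}
\text{the parent has }\lesssim\min(\xi,\eta)^2\text{ children.}
\end{equation}

Assume that $a_0/a\le b_0/b$. Sample each lower curve with probability $1/(2a)$ and each upper curve with probability $1/(2b)$. With probability $\gtrsim1$, a given child has exactly two sampled lower curves and one sampled upper curve, and these cross pairwise. Call it {\em successful\/} in this case.

In each slab, choose a maximal set of disjoint pairs of sampled lower curves that cross twice over the slab, and {\em mark\/} their curves there. All these lenses form a packing, so the expected number of marks is $\lesssim(a_0/a)^\alpha$. Discard the children containing a curve marked in their slab. Each mark discards $\lesssim K$ children, which accounts for the first term.

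In a parent, the unmarked sampled lower curves are pseudolines. A successful child shares a sampled curve with $\lesssim1$ children over the same subslab. It shares its crossing pair of lower curves with $\lesssim1$ successful children altogether. So Lemma~\ref{l_lines}(a) applies to a $\gtrsim1$ fraction of the remaining successful children. By concavity, their expected number is $\lesssim(\xi\eta)^{2/3}+\xi$. By~\eqref{e_children}, we may replace $\xi$ by $\min(\xi,\eta^2)\le(\xi\eta)^{2/3}$.
\end{proof}

\begin{lemma}\label{l_refine}
Let $\alpha$ be admissible for $\nu$, and let a block $Z$ be divided into $K\le N$ slabs. There is a system of rich subblocks over these slabs with potential $\lesssim|Z|^{\alpha/2}$, such that the lenses outside the system have cost $\lesssim K(a+b)$.
\end{lemma}

\begin{proof}
We reach the partition in $O(1/\varepsilon)$ rounds, each of which divides every slab into at most $N^\varepsilon$ parts. Consider a current block. The lenses whose span contains a new dividing point $x$ are the pairs with $f(x)>g(x)$. By Lemma~\ref{l_compare}, their cost is $\lesssim$ the number of curves of the block. Over each new slab we distribute the other lenses into subblocks by Lemma~\ref{l_compare}, and apply Lemma~\ref{l_rich} to each subblock. This gives a new system of rich blocks. The total cost of all rounds is as claimed.

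Let $\Phi_i$ be the potential after $i$ rounds. Group the new blocks by the dyadic ranges of their two sizes, and apply Lemma~\ref{l_count} to each group and its parents. Since $\alpha/2\ge2/3$ and $\min(x,y)^\alpha\le(xy)^{\alpha/2}$, we obtain
$\Phi_{i+1}\lesssim N^\varepsilon|Z|^{\alpha/2}+\Phi_i$.
Thus the factor $N^\varepsilon$ is lost only once, and $\Phi_i\lesssim N^\varepsilon|Z|^{\alpha/2}$ for every $i$.
\end{proof}

\begin{proposition}\label{p_colors}
Let $\alpha$ be admissible both for $\nu$ and for $\mu$. Color the curves of a block $Z$ with $J$ colors. Let $\nu^*$ be the maximum size of a packing of monochromatic lenses formed within $A$ or within $B$. Then
$$\mu(Z)\lesssim J|Z|^{\alpha/2}+a+b+\nu^*.$$
\end{proposition}

\begin{proof}
We maintain a system, starting with $\{Z\}$. In each slab, choose a maximal set of disjoint pairs of curves forming such a monochromatic lens over the slab, and mark their curves there. There are at most $2\nu^*$ marks. Split each block into four subblocks by separating marked curves from unmarked ones.

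Consider a subblock $Y$ whose larger family is unmarked. This family consists of $J$ families of pseudolines. To each of them we apply Lemma~\ref{l_lines}(c), or just admissibility if it is smaller than the opposite family. We get that $\mu(Y)$ is $\lesssim J|Y|^{\alpha/2}$ plus the number of curves of $Y$. We remove $Y$ from the system.

In each remaining subblock at least half of the curves are marked, so these subblocks have $\lesssim\nu^*$ curves in total. Divide each slab into at most $N^\varepsilon$ slabs with nearly equal numbers of crossings, and apply Lemma~\ref{l_refine} to the remaining subblocks. The cost of this step, and the total number of curves in the new system, are $\lesssim N^\varepsilon\nu^*$. The potential stays $\lesssim|Z|^{\alpha/2}$. After $O(1/\varepsilon)$ rounds no slab contains a lens.
\end{proof}

\subsection{Packings of lenses}

\begin{proposition}\label{p_packing}
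The exponent $4/3$ is admissible for $\nu$.
\end{proposition}

The idea is that an extremal example with a larger exponent has to be extremal at every scale. We sort its curves into classes that follow similar routes. A class gathers in few blocks, so a small sample of it represents the class in most of them. Such a sample has few lenses of its own and behaves like a family of pseudolines, for which the exponent is $4/3$.

\begin{proof}
Let $\alpha$ be the smallest exponent admissible for $\nu$, and suppose that $\alpha>4/3$. Take a sequence of blocks $Z_0$ with $N\to\infty$ curves and packings $E$ with $|E|\approx N^\alpha$. We pass to subsequences whenever convenient.

\begin{claim}
If a system over at most $N^{1/3}$ slabs contains $\gtrsim N^\alpha$ lenses of $E$, then its potential is $\gtrsim N^\alpha$.
\end{claim}

Indeed, suppose that the potential is at most $N^{\alpha-2c}$ for a small constant $c>0$. Color the curves evenly with $J=\lceil N^c\rceil$ colors, and sum Proposition~\ref{p_colors} over the system. By Lemma~\ref{l_overlap}, the terms $\nu^*$ add up to $\lesssim J(N/J)^\alpha$. We get $N^\alpha\lesssim N^{\alpha-c}+N^{4/3}+N^{\alpha-c/3}$, which is false.

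{\bf Step 1: a uniform hierarchy.} Fix a large integer $M$, and put $K=\lfloor N^{1/(3M)}\rfloor$, $L=56$ and $Q=K^{12}$. For $s=0,\dots,M$ take nested partitions into $K^s$ slabs, each containing the left endpoints of $O(|E|/K^s)$ spans, and each divided into $K$ slabs at the next level.

At the left end of every slab of level $L$, divide the $N$ curves evenly into $Q$ {\em windows\/} of consecutive curves. The {\em label\/} $\lambda(h)$ of a curve is the list of its windows. It is determined by the position of $h$ relative to fewer than $QK^L$ points. Pseudo-parabolas cannot shatter four points, since two opposite alternating patterns would force three crossings. By the Sauer--Shelah lemma there are $O((QK^L)^3)=O(K^{204})$ labels.

Apply Lemma~\ref{l_refine} level by level. All but $\lesssim N^{4/3}$ lenses $(f,g)\in E$ can then be assigned a chain $Z_0,Z_1,\dots,Z_M$, in which each block is a rich child of the previous one. Keep $\approx N^\alpha$ of these lenses so that the following numbers are fixed up to a factor of two: the sizes $a_s,b_s$ of the families of $Z_s$, and the numbers $c_1,c_2$ of crossings on $f$ and on $g$ over the slab of $Z_L$. Let $W$ be the window of $f$ for that slab. Now apply Lemma~\ref{l_uniform} to all tuples formed from the attributes
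$$f,\ g,\ \lambda(f),\ \lambda(g),\ W,\ Z_1,\dots,Z_M,$$
and call the resulting packing $E$ again. For such tuples $U,V$, let $[U]$ be the number of values of $U$ on $E$. Every value of $V$ occurs with $\approx[U|V]:=[U,V]/[V]$ values of $U$.

A curve is {\em active\/} in a block if it belongs to a lens of $E$ assigned to that block. Put $P_s=[Z_s]$, $x_s=N/a_s$ and $y_s=N/b_s$. The blocks of level $s$ have potential $\lesssim N^\alpha$. By the claim, they still have potential $\gtrsim N^\alpha$ when reduced to their active curves. Therefore
\begin{equation}\label{e_tight}
[f|Z_s]\approx a_s,\qquad[g|Z_s]\approx b_s,\qquad P_s\approx(x_sy_s)^{\alpha/2}.
\end{equation}
Each curve is in $\lesssim K^s$ blocks of level $s$, so $P_s\lesssim K^s\min(x_s,y_s)\lesssim K^sP_s^{3/4}$. Together with the choice of slabs, this gives
\begin{equation}\label{e_growth}
K^s\lesssim P_s\lesssim K^{4s}.
\end{equation}
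Put $\xi_s=x_s/x_{s-1}$ and $\eta_s=y_s/y_{s-1}$. Both are $\gtrsim1$.

{\bf Step 2: the blocks are nearly balanced.} Lemma~\ref{l_count} gives
$$P_s\lesssim K\min(x_s,y_s)^\alpha+P_{s-1}(\xi_s\eta_s)^{2/3}.$$
If $x_s$ and $y_s$ differ by a factor of at least $K^2$, the first term is $\lesssim K^{1-\alpha}P_s$ and can be dropped. Then $(\xi_s\eta_s)^{\alpha/2}\lesssim(\xi_s\eta_s)^{2/3}$, and so $\xi_s\approx\eta_s\approx1$. By induction, $x_s$ and $y_s$ always differ by a factor $\lesssim K^2$. Hence
\begin{equation}\label{e_balance}
x_s,\,y_s\lesssim KP_s^{1/\alpha}.
\end{equation}

{\bf Step 3: the active curves form many lenses.} Reduce the blocks of level $s$ to their active curves. Let $\Lambda_s$ be the total number of their lenses, whether in $E$ or not. Lemma~\ref{l_rich} replaces them by rich blocks $Y$ with $\sum|Y|\lesssim\Lambda_s$ and $\sum|Y|^{1/2}\lesssim P_s(a_sb_s)^{1/2}$. By the claim and H\"older's inequality,
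$$P_s(a_sb_s)^{\alpha/2}\lesssim\sum|Y|^{\alpha/2}\lesssim\bigl(P_s(a_sb_s)^{1/2}\bigr)^{2-\alpha}\Lambda_s^{\alpha-1}.$$
Thus $\Lambda_s\gtrsim P_sa_sb_s$.

{\bf Step 4: a block sees few labels.} Put $J_s=[\lambda(f)|Z_s]$ and $J'_s=[\lambda(g)|Z_s]$. Clearly $J_s\lesssim J_{s-1}$ and $J'_s\lesssim J'_{s-1}$. We show that
\begin{equation}\label{e_labels}
J_L\lesssim J_0/Q,\qquad J'_L\lesssim J'_0/Q.
\end{equation}
By~\eqref{e_growth} and~\eqref{e_balance}, a lower curve occurring in $E$ is active over $\approx P_L/x_L\gtrsim P_L^{1/4}/K\gtrsim K^{13}$ slabs of level $L$. It has at most $2N$ crossings, so $c_1\lesssim N/K^{13}$. The same holds for $c_2$. For $(f,g)\in E$, any curve between $f$ and $g$ at the left end of the slab crosses one of them over the slab. So $g$ lies in $W$ or in an adjacent window.

Split the lenses of each $Z_L$ according to $W$, into $\omega\approx[W|Z_L]$ groups. The curves occurring in the groups form a system of $\approx P_L\omega$ blocks, each with $\lesssim a_L/\omega$ lower and $\lesssim b_L/\omega$ upper curves. Its potential is $\lesssim\omega^{1-\alpha}N^\alpha$, so $\omega\lesssim1$ by the claim. Hence only $\lesssim N/Q$ curves carry the labels occurring in a given $Z_L$. Each lower label is carried by $\gtrsim N/J_0$ curves, and each upper label by $\gtrsim N/J'_0$ curves. This proves~\eqref{e_labels}.

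{\bf Step 5: sampling within the labels.} Let $L<s\le M$, and consider only active curves. Every lower label occurring in a block of level $s$ has $\approx a_s/J_s$ curves there. Let $m$ be the largest of these numbers, and define $m'\approx b_s/J'_s$ likewise. Sample lower curves with probability $1/(2m)$ and upper curves with probability $1/(2m')$.

Call $(Z_s,i,j)$ {\em successful\/} if $Z_s$ has a lens of two sampled curves, active in $Z_s$, with labels $i$ and $j$. With constant probability, exactly one curve is sampled from each of these two classes. By Step~3, the expected number of successful triples is therefore $\gtrsim P_sJ_sJ'_s$.

In each slab of level $s-1$, mark the curves of a maximal set of disjoint pairs of sampled lower curves that have equal labels and cross twice over the slab. The expected number of all sampled lower curves with a given label is $\approx x_sJ_s/J_0\gtrsim1$. By admissibility, \eqref{e_labels} and~\eqref{e_balance}, the expected number of marks is
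$$\lesssim J_0(x_sJ_s/J_0)^\alpha\lesssim J_sx_s^\alpha Q^{-1/3}\lesssim P_sJ_s/K^2.$$
A mark affects $\lesssim KJ'_s$ triples. So in expectation only $\lesssim P_sJ_sJ'_s/K$ triples are affected, and we discard them. We treat the upper curves in the same way.

Fix a parent $Z_{s-1}$ and two labels $i,j$. Its unmarked sampled curves with these labels form two families of pseudolines, of expected sizes $\lesssim\xi_s$ and $\lesssim\eta_s$. By Lemmas~\ref{l_overlap} and~\ref{l_lines}(b), the expected number of remaining successful triples $(Z_s,i,j)$ with this parent is $\lesssim(\xi_s\eta_s)^{2/3}+\xi_s+\eta_s$. By~\eqref{e_children}, the last two terms may be dropped. Consequently
$$P_sJ_sJ'_s\lesssim P_{s-1}J_{s-1}J'_{s-1}(\xi_s\eta_s)^{2/3}.$$
Multiplying these inequalities for $s=L+1,\dots,M$ and using~\eqref{e_tight}, we get
$$(P_M/P_L)^{1-4/(3\alpha)}\lesssim J_0J'_0\lesssim K^{408}.$$
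But $P_M/P_L\gtrsim K^{M-4L}$ by~\eqref{e_growth}. For large $M$ this is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{t_para}}

The first statement follows from Proposition~\ref{p_packing}. Let $\gamma$ be the smallest exponent admissible for $\kappa$. Divide a block with $N$ curves into $\lceil N^{1/3}\rceil$ slabs with $O(N^{5/3})$ crossings each, and apply Lemma~\ref{l_refine} with $\alpha=4/3$. At cost $\lesssim N^{4/3}$ we obtain rich blocks $Y$ with $\sum|Y|^{2/3}\lesssim N^{4/3}$. By richness, $|Y|\lesssim N^{5/3}$.

Apply Proposition~\ref{p_colors} to each $Y$, with $\alpha=\gamma$ and $J=1$. By Lemma~\ref{l_overlap} and Proposition~\ref{p_packing}, the terms $\nu^*$ add up to $\lesssim N^{4/3}$. We get a cover of size
$$\lesssim N^{4/3}+\sum|Y|^{\gamma/2}\lesssim N^{4/3+(5/6)(\gamma-4/3)}.$$
By minimality, $\gamma=4/3$.

To prove~\eqref{e_main}, compare the curves of $A$ and $B$ at both ends using Lemma~\ref{l_compare}. This covers the pairs crossing once, and distributes the lenses into blocks so that each curve is in $\lesssim1$ of them. Apply Proposition~\ref{p_colors} to these blocks with $\alpha=4/3$ and $J=1$. \qed

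\medskip
Note that in the resulting cover, the lenses are covered by bicliques consisting of lenses only.

\section{The upper bound for arbitrary curves}\label{s_general}

Call a class of $2$-intersecting families {\em good\/} if both statements of Theorem~\ref{t_para} hold for its members. We use two kinds of {\em cells}. When the curves are $x$-monotone, a cell is a {\em trapezoid}, the region between two $x$-monotone curves over an interval. Otherwise it is a topological disc. A curve in a cell is a {\em chord\/} if both its endpoints are on the boundary, and is {\em loose\/} otherwise. One reduction from loose curves to chords will be applied twice, once for each kind of cells.

\subsection{Cutting a cell}

\begin{lemma}\label{l_cut}
Let $A\cup B$ be a $2$-intersecting family in a cell, and let $4\le r^2\le\min(a,b)$. After removing $\lesssim r$ curves, the cell can be divided into cells of the same kind so that $A$ is cut into $\lesssim ra$ pieces, $B$ is cut into $\lesssim rb$ pieces, and the interior of each cell contains at most $a/r^2$ endpoints of $A$ and at most $b/r^2$ endpoints of $B$.
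\end{lemma}

\begin{proof}
For trapezoids, remove a random sample of $O(r\log N)$ curves from each family and take its vertical decomposition. It has $\lesssim r^2$ trapezoids, and with positive probability each is met by at most $a/r$ curves of $A$ and $b/r$ curves of $B$~\cite{CS}. Then add $O(r^2)$ vertical walls to balance the endpoints.

For discs we use the planar separator theorem in the following form~\cite{AST}. For a plane graph with $v$ weighted vertices, some simple closed curve meets the graph only in $O(\sqrt v)$ vertices and has at most two thirds of the weight on either side.

Replace each curve of $A$ by $b$ parallel copies with the same endpoints, and each curve of $B$ by $a$ such copies. The resulting plane graph has $O(a^2b^2)$ edges. Give weight $1/a$ to the endpoints of $A$ and $1/b$ to those of $B$. Apply the theorem recursively until each region has weight at most $1/r^2$. The depth is $O(\log r)$, and $O(r^2)$ regions are split at each depth. By the Cauchy--Schwarz inequality, the walls pass through $\lesssim rab$ vertices. For each curve keep a copy that meets the walls least often, and move the walls off the crossings.

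The numbers of pieces are now as required, but a component of a region may have $O(\log r)$ holes. We connect its boundary components by slits, using an idea from~\cite{KPRT}. Call two pieces, or boundary points, adjacent if they meet or can be joined within the region without meeting other pieces. Join two boundary points by a shortest sequence of adjacent pieces, and draw the slit closely along it. By minimality, any piece meets at most three members of the sequence, so it crosses the slit $O(1)$ times. Cutting along all the slits produces discs, and multiplies the numbers of pieces by $O(\log r)$.
\end{proof}

\subsection{Reduction to chords}

We first explain how to extend chords. Deform a trapezoid into a rectangle, preserving vertical lines. Extend each end of an $x$-monotone chord that lies on the top or bottom side by a ray of slope $\pm1$, leaving the rectangle and keeping the curve $x$-monotone. A new crossing arises only for chords with disjoint $x$-ranges, and only once for each such pair. So we obtain pseudo-parabolas with the same lenses. Two chords cross exactly once if and only if their endpoints alternate on the boundary, and such pairs are covered by Lemma~\ref{l_compare}. Therefore {\em $x$-monotone chords of a trapezoid form a good class}.

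If no two chords cross twice, this extension gives pseudolines. Chords of a disc with no lenses can also be extended to pseudolines. Make the disc round, with the endpoints in general position, and continue each chord along the line through its endpoints. Any two of the extended curves cross once, so a homeomorphism makes all of them $x$-monotone~\cite{G}. In both cases, Lemma~\ref{l_base} applies to chords without lenses and arbitrary other curves in the cell.

\begin{proposition}\label{p_reduce}
Suppose that for one kind of cells, the families of chords form a good class. Let $A\cup B$ be a $2$-intersecting family in a cell of this kind. Then $\kappa(A,B)$ satisfies~\eqref{e_main} and is $\lesssim(a+b)^{4/3}$. For trapezoids the same holds for $\nu(A,B)$.
\end{proposition}

\begin{proof}
Put $r=N^\varepsilon$. A {\em task\/} consists of a cell and two families $A',B'$ in it, formed by $a'$ pieces of curves of $A$ and $b'$ pieces of curves of $B$. Each of the two families consists only of chords or only of loose curves. We start with at most four tasks, and in each round we treat every task as follows.
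\begin{enumerate}
\item If both families consist of chords, finish the task by~\eqref{e_main}.
\item Suppose that only $A'$ consists of chords and $a'>b'^2$. Choose a maximal set of disjoint pairs of $A'$ forming lenses. By Lemma~\ref{l_base}, the unpaired chords contribute $\lesssim a'$. Remove them, so that at most $2\nu(A')$ chords remain. Proceed in the same way with the roles exchanged.
\item If a family now has fewer than $r^2$ members, finish the task pair by pair. Otherwise apply Lemma~\ref{l_cut}, and treat the removed curves pair by pair. In each new cell form four tasks by separating chords from loose curves.
\end{enumerate}
Each cut point destroys at most one lens of a packing. The size of a loose family drops by a factor $r^2$ in each round, so there are $O(1/\varepsilon)$ rounds. Every point of a curve is involved in $O_\varepsilon(1)$ tasks.

Consider the tasks created by one cutting in which the second family is loose, and let $a_i,b_i$ be their sizes. By H\"older's inequality,
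$$\sum(a_ib_i)^{2/3}\le\Bigl(\sum a_i\Bigr)^{2/3}\Bigl(\sum b_i^2\Bigr)^{1/3}\lesssim(ra')^{2/3}(b'^2/r^2)^{1/3}=(a'b')^{2/3}.$$
The same holds when the first family is loose. For the tasks with two families of chords we lose a factor $r^{4/3}$, but these tasks are not cut again. Hence the sum of $(a'b')^{2/3}$ over all tasks is $\lesssim r^{4/3}(ab)^{2/3}$.

Let $V$ be the sum of $\nu$ over all families of chords in all tasks. By Lemma~\ref{l_overlap}, $V\lesssim\nu(A)+\nu(B)$. We have a second bound as well. A loose piece contains an original endpoint, so the loose families have total size $O_\varepsilon(a+b)$. Every family of chords descends from a family of chords that is initial or was cut from a loose family. These ancestors have total size $\lesssim r(a+b)$. By Lemma~\ref{l_overlap} and the assumption, $V\lesssim(r(a+b))^{4/3}$.

When a task is cut, its family of chords, if any, has size at most $(a'b')^{2/3}$ or has just been reduced in the second step. So all tasks together have $\lesssim r^{O(1)}((ab)^{2/3}+a+b+V)$ curves. The sum of all contributions obeys a bound of the same form. The two estimates of $V$ give the two statements.
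\end{proof}

\subsection{Proof of Theorem~\ref{t_cover}}

A bound $\mu(A,B)\lesssim(a+b)^{4/3}$ implies $\mu(C)\lesssim|C|^{4/3}$ by splitting $C$ into halves recursively. So Proposition~\ref{p_reduce} for trapezoids shows that $2$-intersecting families of $x$-monotone curves form a good class.

Next consider chords of a disc. Identify the open disc with the plane, so that the chords become two-way infinite curves, and add one more such curve disjoint from the others. The sweeping theorem of Snoeyink and Hershberger~\cite{SH} states that a $2$-intersecting family of two-way infinite curves can be swept, starting from any member, by a curve that always meets each member at most twice. After a homeomorphism, the positions of the sweeping curve are vertical lines. Each chord then splits into at most three $x$-monotone curves. A cover for these pieces gives a cover for the chords, and the splitting destroys only linearly many lenses of a packing. Hence chords of a disc form a good class.

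Proposition~\ref{p_reduce} for discs now gives $\kappa(C)\lesssim|C|^{4/3}$ for every $2$-intersecting family $C$. \qed

\section{The lower bound in Theorem~\ref{t_main}}\label{s_lower}

We follow the idea used for matchings in~\cite{K}: every touching of two curves can be resolved in two ways. We show that the necessary curves fit into a drawing of $G$.

\subsection{The curves}

For a positive integer $q$, let $A$ consist of the $q^3$ lines $y=2ix+j$ with $1\le i\le q$ and $1\le j\le q^2$. Let $B$ consist of the $5q^3$ parabolas $y=x^2-2i'x+j'$ with $1\le i'\le q$ and $1\le j'\le5q^2$. A line and a parabola touch if $j'=j+(i+i')^2$, and they do so at $x=i+i'$. There are $q^4$ touching pairs, and the touchings on one parabola have distinct integer $x$-coordinates.

Near each touching, raise or lower the parabola by a smooth bump with very small first and second derivatives. Any two curves of the same family still cross at most once. The difference of a curve of $B$ and a curve of $A$ is still strictly convex. The $2^{q^4}$ choices give pairwise different sets of crossing pairs, and a further perturbation ensures general position. Restrict the curves to an interval so long that all of $A$ is below all of $B$ at both ends.

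\subsection{The drawing}

If $\Delta(G)\le(1-\varepsilon)m$, then $G$ has $\Omega(m^2)$ pairs of independent edges. This is clear for $\Delta(G)\le m/4$. Otherwise, each of the at least $\varepsilon m$ edges avoiding a vertex of maximum degree is independent of all but two edges at that vertex. For a random partition of the vertices into $V_1,\dots,V_4$, the product of the number of $V_1V_2$-edges and the number of $V_3V_4$-edges thus has expectation $\Omega(m^2)$. So for some partition and some $q=\Omega(m^{1/3})$, we can select $q^3$ edges of the first kind and $5q^3$ of the second.

Place the curves in the middle of a rectangle. Put $V_1$ below $V_3$ on its left side, and $V_2$ below $V_4$ on its right side. Join the left ends of $A$ to $V_1$, and those of $B$ to $V_3$, without crossings, so that each vertex receives one curve for each of its selected edges. At each such vertex, assign the curves to the edges so that the order of their right ends agrees with the order of the other endpoints. Then join the right ends to these endpoints by straight segments.

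The segments add at most one crossing to a pair of edges of the same kind. They add none to adjacent edges, and none to edges of different kinds. Finally, draw the unselected edges outside the rectangle as a simple drawing, which is possible since all vertices lie on its boundary. We obtain $2^{q^4}=2^{\Omega(m^{4/3})}$ pairwise weakly nonisomorphic $2$-simple drawings of $G$. \qed

\section{Concluding remarks and open problems}

The upper bound in Theorem~\ref{t_main} remains valid if adjacent edges may cross twice as well. Because Proposition~\ref{p_packing} is proved by contradiction, we have no explicit form of the $o(1)$ term.

\begin{problem}
Is $T_2(G)\le2^{O(m^{4/3})}$ for every graph $G$ with $m$ edges? Does the intersection graph of every $2$-intersecting family of $n$ curves have a biclique cover of size $O(n^{4/3})$?
\end{problem}

Our argument depends on the fact that a lower and an upper curve of a block form at most one lens. This is what orders the partners of a curve in Lemma~\ref{l_partition}. We do not know what happens when more crossings are allowed.

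\begin{problem}
For fixed $k\ge3$, what is the number of intersection graphs of $n$ curves, any two of which cross at most $k$ times?
\end{problem}

\begin{thebibliography}{99}
\small

\bibitem{A+} P. K. Agarwal, E. Nevo, J. Pach, R. Pinchasi, M. Sharir and S. Smorodinsky, Lenses in arrangements of pseudo-circles and their applications, {\em J. ACM\/} 51 (2004), 139--186.

\bibitem{AS} P. K. Agarwal and M. Sharir, Pseudo-line arrangements: duality, algorithms, and applications, {\em SIAM J. Comput.} 34 (2005), 526--552.

\bibitem{AST} N. Alon, P. Seymour and R. Thomas, Planar separators, {\em SIAM J. Discrete Math.} 7 (1994), 184--193.

\bibitem{CW} B. Chazelle and E. Welzl, Quasi-optimal range searching in spaces of finite VC-dimension, {\em Discrete Comput. Geom.} 4 (1989), 467--489.

\bibitem{CS} K. L. Clarkson and P. W. Shor, Applications of random sampling in computational geometry, II, {\em Discrete Comput. Geom.} 4 (1989), 387--421.

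\bibitem{CP} Cutting circles and parabolas into fewer pseudosegments, preprint, arXiv:2612.08300 (2026).

\bibitem{Do} T. Do, Representation complexities of semialgebraic graphs, {\em SIAM J. Discrete Math.} 33 (2019), 1864--1877.

\bibitem{FPS} J. Fox, J. Pach and A. Suk, Enumeration of intersection graphs of $x$-monotone curves, arXiv:2405.20547; preliminary version in {\em Proc. GD 2024}.

\bibitem{G} J. E. Goodman, Proof of a conjecture of Burr, Gr\"unbaum, and Sloane, {\em Discrete Math.} 32 (1980), 27--35.

\bibitem{JJMT} B. Janzer, O. Janzer, A. Methuku and G. Tardos, Tight bounds for intersection-reverse sequences, edge-ordered graphs, and applications, {\em J. London Math. Soc.} 112 (2025), e70324.

\bibitem{K} J. Kyn\v cl, Improved enumeration of simple topological graphs, {\em Discrete Comput. Geom.} 50 (2013), 727--770.

\bibitem{KPRT} J. Kyn\v cl, J. Pach, R. Radoi\v ci\'c and G. T\'oth, Saturated simple and $k$-simple topological graphs, {\em Comput. Geom.} 48 (2015), 295--310.

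\bibitem{MT} A. Marcus and G. Tardos, Intersection reverse sequences and geometric applications, {\em J. Combin. Theory Ser. A\/} 113 (2006), 675--691.

\bibitem{M} J. Matou\v sek, Reporting points in halfspaces, {\em Comput. Geom.} 2 (1992), 169--186.

\bibitem{PS} J. Pach and M. Sharir, On vertical visibility in arrangements of segments and the queue size in the Bentley--Ottmann line sweeping algorithm, {\em SIAM J. Comput.} 20 (1991), 460--470.

\bibitem{PT} J. Pach and G. T\'oth, How many ways can one draw a graph?, {\em Combinatorica\/} 26 (2006), 559--576.

\bibitem{SH} J. Snoeyink and J. Hershberger, Sweeping arrangements of curves, in {\em Discrete and Computational Geometry}, DIMACS Ser. 6, AMS, 1991, 309--349.

\bibitem{Sz} L. A. Sz\'ekely, Crossing numbers and hard Erd\H{o}s problems in discrete geometry, {\em Combin. Probab. Comput.} 6 (1997), 353--358.

\bibitem{TT} H. Tamaki and T. Tokuyama, How to cut pseudoparabolas into segments, {\em Discrete Comput. Geom.} 19 (1998), 265--290.

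\end{thebibliography}

\end{document}
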